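\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pt}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Mc}{M_{\rm c}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\ps}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[The blowup conjecture for the boson star equation]{The blowup conjecture for the $L^2$-critical boson star equation}
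\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the blowup conjecture of Lenzmann and Lewin for the equation
$$i\pt_t u=\sqrt{-\Delta+m^2}\,u-(|x|^{-1}*|u|^2)u\qquad\text{in }\R^3,$$
for arbitrary data in $H^{1/2}$. A solution that blows up in finite time concentrates at finitely many points, each of which absorbs at least the critical mass. Away from these points it converges strongly, not only in $L^2$ but in $H^{1/2}$, and in $H^s$ if the datum is in $H^s$.

We also prove that blowup occurs without symmetry, for a nonempty open set of data in $H^{1/2}$. Finally, for each $L$ we find solutions with exactly $L$ singular points and mass arbitrarily close to $L$ times the critical mass, so that the bounds in the conjecture are optimal.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

This paper concerns the singularities of solutions to the boson star equation
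\begin{equation}\label{eq:pde}
i\pt_t u=\sqrt{-\Delta+m^2}\,u-(|x|^{-1}*|u|^2)u,\qquad u(0)=u_0\in H^{1/2}(\R^3),
\end{equation}
where $m\geq0$. It is the mean-field equation of a gas of pseudo-relativistic bosons under Newtonian attraction \cite{ElSc}, and a singularity represents the collapse of the star.

We first fix notation and collect the known facts. Put
$$A=\sqrt{-\Delta+m^2},\quad \rho=|u|^2,\quad V=V_u=|x|^{-1}*|u|^2,\quad J[u]=\Im(\bar u\nabla u),$$
and let $K[u]=\||\nabla|^{1/2}u\|_{L^2}^2$ and $\cD[u]=\int V\rho$. The mass, energy and momentum are
$$M[u]=\int\rho,\qquad E[u]=\frac12\ps{u,Au}-\frac14\cD[u],\qquad P[u]=\int J[u].$$
By \cite{Le}, a datum in $H^s$ with $s\geq1/2$ has a unique maximal solution $u\in C^0([0,T);H^s)$. It depends continuously on $u_0$ and conserves $M$ and $E$. The time $T$ does not depend on $s$, and if $T<\infty$, then $\|u(t)\|_{H^{1/2}}\to\infty$ as $t\to T^-$. The \emph{critical mass} $\Mc$ is the largest constant for which
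\begin{equation}\label{eq:GN}
\cD[v]\leq\frac{2}{\Mc}M[v]K[v]\qquad\text{for all }v\in H^{1/2}.
\end{equation}
It is the mass of the ground state \cite{LiYa87,Le}, whose uniqueness was recently proved in \cite{CGWY}. Solutions with $M[u_0]<\Mc$ are global. Fr\"ohlich and Lenzmann \cite{FrLe} showed that radial data in $C_c^\infty$ with negative energy blow up in finite time; see also \cite{CHKL}.

\subsection{Description of blowup for general data}
Lenzmann and Lewin \cite[Theorem~1]{LeLe} proved the following for every solution with $T<\infty$. There are $u_*\in L^2$ and a positive measure $\mu$ of total mass $M[u_0]$ such that
\begin{equation}\label{eq:LL}
u(t)\wto u_*\ \text{ in }L^2,\qquad |u(t)|^2\wto\mu\qquad\text{as }t\to T^-,
\end{equation}
where the measures are tested against bounded continuous functions. Moreover, $\mu$ has at least one atom of mass $\geq\Mc$. They conjectured \cite[Conjecture~1]{LeLe} that $\mu-|u_*|^2$ is a finite sum of such atoms, and that $u(t)$ converges strongly in $L^2$ away from them. They proved this for radial solutions. Our first result settles the conjecture and strengthens its conclusion. We write $C_b^\infty$ for the real functions on $\R^3$ that are bounded with all their derivatives.

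\begin{thm}[\bf Blowup Conjecture]\label{thm:main}
Let $m\geq0$, and let $u\in C^0([0,T);H^{1/2})$ be a solution of \eqref{eq:pde} that blows up at time $T<\infty$. Then
$$S:=\{x\in\R^3:\mu(\{x\})\geq\Mc\}=\{x_1,\dots,x_L\}$$
is finite and nonempty, and the following holds.
\begin{enumerate}
\item[$(i)$] {\bf Structure of the blowup measure:} We have
$$\mu=\sum_{j=1}^LM_j\delta_{x_j}+|u_*|^2,\qquad M_j\geq\Mc.$$
In particular, $1\leq L\leq(M[u_0]-M[u_*])/\Mc$.
\item[$(ii)$] {\bf Strong convergence away from $S$:} If $\chi\in C_b^\infty$ vanishes near $S$, then
$$\chi u(t)\to\chi u_*\quad\text{strongly in }H^{1/2}\text{ as }t\to T^-.$$
If $u_0\in H^s$ for some $s>1/2$, then the convergence holds in $H^s$.
\item[$(iii)$] {\bf Blowup at each point of $S$:} If $\chi\in C_b^\infty$ does not vanish at some point of $S$, then $\liminf_{t\to T^-}(T-t)K[\chi u(t)]>0$.
\end{enumerate}
\end{thm}

Some comments are in order.

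\subsubsection*{Regularity of $u_*$}
The conjecture consists of $(i)$ and the $L^2$ version of $(ii)$. Part $(ii)$ is new for radial solutions too. For these, \cite[Theorem~2]{LeLe} gives weak convergence in $H^{1/2}$ away from the origin under the extra assumption $xu_0\in H^{1/2}$, and asks whether that assumption is needed. It is not, and the convergence is strong.

\subsubsection*{Comparison with NLS}
The conjecture is modelled on one of Merle and Rapha\"el \cite{MeRa} for the mass-critical NLS. That conjecture was recently treated by Kwak and Kwon \cite{KwKw} for radial solutions and by Zhang \cite{Zh} in general. Zhang's proof uses a localized variance identity, Strichartz estimates and the scattering theory in $L^2$. Equation \eqref{eq:pde} has no such local theory in $L^2$ (see \cite{HeLe}), and our method is different.

\subsection{Blowup without symmetry}
The existence of non-radial blowup solutions is listed as an open problem in \cite{LeLe}. We know of no later examples, apart from translates of radial ones. The next two results provide many.

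\begin{thm}[\bf Non-radial Blowup]\label{thm:open}
For every $\Lambda>0$ there is $\alpha>0$ with the following property. If $m\geq0$ and $u_0\in H^{1/2}$ satisfies
\begin{equation}\label{eq:hyp}
M[u_0]<\Mc+\alpha,\qquad E[u_0]<0,\qquad |P[u_0]|<\Lambda|E[u_0]|,
\end{equation}
then the solution of \eqref{eq:pde} blows up in finite time.
\end{thm}

\begin{thm}[\bf Optimality]\label{thm:multi}
For every $m\geq0$, every integer $L\geq1$ and every $\eta>0$, there is $u_0\in C_c^\infty$ with $M[u_0]<L\Mc+\eta$ whose solution blows up in finite time at exactly $L$ points.
\end{thm}

\subsubsection*{Stability and sharpness}
The conditions \eqref{eq:hyp} define a nonempty open subset of $H^{1/2}$. The condition on $P$ is automatic for real data and for even data. Theorem~\ref{thm:multi} shows that $\Mc$ cannot be replaced by a larger constant in Theorem~\ref{thm:main}$(i)$, for any value of $L$.

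\subsubsection*{Related results}
For the one-dimensional cubic half-wave equation, Park \cite{Pa} proved blowup for even data with negative energy and nearly critical mass, using a computer-assisted spectral estimate. Our proof needs no spectral information on the ground state. Solutions with several blowup points were constructed by Merle \cite{Me} for NLS and by Cao, Su and Zhang \cite{CSZ} for the half-wave equation.

\subsubsection*{What remains open}
We do not prove the quantization $M_j=\Mc$ suggested in \cite{LeLe} for nearly critical mass. Nor do we know whether the conditions on $M$ and $P$ in \eqref{eq:hyp} can be dropped for non-radial data.

\medskip
We now describe the proofs. In the radial case, \cite{LeLe} bounds $V$ away from the origin by Newton's theorem. We use instead a local energy estimate in backward cones, as is classical for wave equations (see, e.g., \cite{Str}). The energy flux of \eqref{eq:pde} is nonlocal and has no sign. However, it is bounded by a weighted kinetic energy, with a constant that does not depend on the speed of the cone. The motion of the cone produces the same weighted quantity, with a good sign whenever the local mass is below $\Mc$. So it suffices to let the cone shrink fast enough. All nonlocal tails are controlled by the mass alone, and no bound on the blowup rate is needed.

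Theorems~\ref{thm:open} and~\ref{thm:multi} rest on a localized virial identity, in the tradition of Ogawa and Tsutsumi \cite{OgTs} and of Boulenger, Himmelsbach and Lenzmann \cite{BHL}. The closest argument is that of Nguyen and Dinh \cite{NgDi} for radial solutions of the NLS with dispersion $(-\Delta)^s$, $1/2<s<1$. Like them, we use a vector field whose deviation from the dilation field yields a weighted Sobolev norm. Their argument ends with an inequality $y'\gtrsim y^{2s}$, which gives no blowup at $s=1/2$. We let the localization radius shrink to zero, and we let the center follow the concentrating mass.

\medskip
\noindent{\bf Conventions.} Scalar products are antilinear in the first argument, and $M=M[u_0]$. For a bounded real Lipschitz function $f$ we write $\cC_f=i[A,f]$. The standard estimates that we use are collected in Appendix~\ref{app:A}.

\section{Proof of Theorem \ref{thm:main}}

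Let $u$ be as in Theorem~\ref{thm:main}. The set $S$ is finite because $\mu$ is a finite measure. For a bounded real Lipschitz function $\phi$, define the local energy
$$\cE_\phi[u]=\Re\ps{\phi u,Au}-\frac12\int\phi V\rho.$$

\subsection*{Step 1 (Flux of the Local Energy)}

\begin{lemma}\label{lem:flux}
Let $f\in C_b^\infty$ with $0\leq f\leq1$. There is $C_1>0$, depending only on $f$, $m$ and $M$, with the following property. For $c>0$ and $t_0\in[0,T)$, put
$$h(t,x)=\big(f(x)-c(t-t_0)\big)_+.$$
Then, for $t_0\leq t<T$,
\begin{equation}\label{eq:flux}
\cE_{h(t)^3}[u(t)]-\cE_{h(t_0)^3}[u(t_0)]\leq\int_{t_0}^t\Big(-3c\,\cE_{h^2}[u]+C_1K[hu]+C_1\Big)\,ds.
\end{equation}
\end{lemma}

\begin{proof}
Both sides of \eqref{eq:flux} are continuous in $u\in C^0([0,t];H^{1/2})$, so we may assume $u_0\in H^2$. Put $\phi=h^3$ and $A_\phi=\frac12(\phi A+A\phi)$. We have
$$i[A,A_\phi]=\frac i2[A^2,\phi]=\frac i2[-\Delta,\phi],\qquad -i[V,A_\phi]=\frac12(\phi\,\cC_V+\cC_V\phi).$$
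Therefore
$$\frac d{dt}\Re\ps{\phi u,Au}=\Re\ps{(\pt_t\phi)u,Au}+\int\nabla\phi\cdot J[u]+\Re\ps{\phi u,\cC_Vu}.$$
Next, let
$$G(x)=\int\frac{\phi(y)-\phi(x)}{|x-y|}\rho(y)\,dy.$$
By \eqref{eq:mass} and the symmetry of the Coulomb kernel,
$$\frac d{dt}\,\frac12\int\phi V\rho=\frac12\int(\pt_t\phi)V\rho+\ps{u,\cC_{\phi V}u}+\frac12\ps{u,\cC_Gu}.$$
We subtract, using $\cC_{\phi V}=\cC_\phi V+\phi\,\cC_V$ and $\pt_t\phi=-3ch^2$. The terms with $\cC_V$ cancel, and we obtain
\begin{equation}\label{eq:id}
\frac d{dt}\cE_\phi[u]=-3c\,\cE_{h^2}[u]+\int\nabla\phi\cdot J[u]-\Re\ps{Vu,\cC_\phi u}-\frac12\ps{u,\cC_Gu}.
\end{equation}
Put $v=hu$. It remains to bound the last three terms by $C(\|v\|_{H^{1/2}}^2+1)$. We only use that $0\leq h\leq1$, that $|\nabla h|\leq|\nabla f|$, and that $h-f$ is constant in $x$ on $\{h>0\}$. Thus the constants do not depend on $c$ or $t_0$.

\emph{First term.} It equals $3\int\nabla f\cdot J[v]$, which is $O(\|v\|_{H^{1/2}}^2)$ by \eqref{eq:multLip}.

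\emph{Second term.} For all $x,y$ we have
$$h(y)^3-h(x)^3=3h(x)h(y)\big(f(y)-f(x)\big)+\big(h(y)-h(x)\big)^3.$$
Hence $\cC_\phi=3h\,\cC_fh+\mathcal R$, where $\mathcal R=i[[[A,h],h],h]$. Since $\cC_f$ is bounded on $H^{1/2}$, the Cauchy--Schwarz inequality and \eqref{eq:V} give
$$|\ps{Vv,\cC_fv}|\leq\Big(\int V|v|^2\Big)^{1/2}\Big(\int V|\cC_fv|^2\Big)^{1/2}\lesssim\|v\|_{H^{1/2}}^2.$$
The kernel of $\mathcal R$ is bounded by $C\min(|x-y|^{-1},|x-y|^{-4})$, a function of $x-y$ in $L^1\cap L^2$. So $\mathcal Ru$ is bounded in $L^2\cap L^\infty$. Also, $V$ is bounded in $L^2+L^\infty$, because $|x|^{-1}$ belongs to that space. It follows that $|\ps{Vu,\mathcal Ru}|\leq\|u\|_{L^2}\|V\mathcal Ru\|_{L^2}\lesssim1$.

\emph{Third term.} With $q=h(y)-h(x)$, we can write $G=3h^2k+g$, where
$$k(x)=\int\frac{q}{|x-y|}\rho(y)\,dy,\qquad g(x)=\int\frac{3h(x)q^2+q^3}{|x-y|}\rho(y)\,dy.$$
Since $|q|\lesssim\min(1,|x-y|)$, differentiation under the integral gives
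$$|k|+|g|+|\nabla g|\lesssim1,\qquad|\nabla k|\lesssim V.$$
Thus $\cC_g$ is bounded on $L^2$ by \eqref{eq:Cal}. By \eqref{eq:V} and \eqref{eq:mult}, multiplication by $k$ is bounded on $H^{1/2}$. Finally, $\cC_{hkh}=\cC_hkh+h\,\cC_kh+hk\,\cC_h$, so that
$$|\ps{u,\cC_{hkh}u}|\leq2|\ps{Av,kv}|+2|\ps{kv,\cC_hu}|\lesssim\|v\|_{H^{1/2}}^2+1.\qedhere$$
\end{proof}

\subsection*{Step 2 (Coercivity below the Critical Mass)}
Applying \eqref{eq:GN} to $hu$ would not control $\int h^2V\rho$, since $V$ carries no weight. To retain the sharp constant, we apply \eqref{eq:GN} on the level sets of $h$.

\begin{lemma}\label{lem:coer}
Let $M_0<\Mc$ and $\kappa>0$. There are $\theta,C_2>0$, depending only on $M_0,\kappa,m,M$, such that
$$\cE_{h^2}[u]\geq\theta K[hu]-C_2$$
whenever $0\leq h\leq1$, $|\nabla h|\leq\kappa$, $M[u]\leq M$ and $\int_{\{h>0\}}|u|^2\leq M_0$.
\end{lemma}

\begin{proof}
Fix $\lambda>1$ with $\lambda^2M_0<\Mc$. Let $\zeta$ be smooth and nondecreasing, with $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[\lambda,\infty)$. For $s>0$ put $\chi_s=\zeta(h/s)$, and let $d\nu=2s\,ds$ on $(0,\infty)$. Then
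\begin{align}
\int\chi_s(x)^2\,d\nu&=a\,h(x)^2\quad\text{with a constant }a\leq1,\label{eq:l1}\\
\int\chi_s(x)^2\chi_s(y)^2\,d\nu&\geq\lambda^{-2}\min\big(h(x),h(y)\big)^2,\label{eq:l2}\\
\int\big(\chi_s(x)-\chi_s(y)\big)^2\,d\nu&\lesssim\big(h(x)-h(y)\big)^2.\label{eq:l3}
\end{align}
The first two are immediate. The third holds because the derivative of $\tau\mapsto\zeta(\tau/\cdot)\in L^2(d\nu)$ has squared norm $2\int\zeta'(\tau/s)^2\,ds/s$, which is finite and independent of $\tau>0$.

We have $h(x)^2\leq\min(h(x),h(y))^2+2\kappa|x-y|$ and $M[\chi_su]\leq M_0$. So \eqref{eq:l2} and \eqref{eq:GN} give
$$\frac12\int h^2V\rho\leq\frac{\lambda^2}2\int\cD[\chi_su]\,d\nu+\kappa M^2\leq\frac{\lambda^2M_0}{\Mc}\int K[\chi_su]\,d\nu+\kappa M^2.$$
Now use the localization formula \eqref{eq:IMS} for $\chi_s$ and for $h$, integrating in $s$ before $x$ and $y$. By \eqref{eq:l1} and \eqref{eq:l3},
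$$\int K[\chi_su]\,d\nu=a\Re\ps{h^2u,|\nabla|u}+O(1)=aK[hu]+O(1).$$
Since $A-|\nabla|$ is bounded, also $\Re\ps{h^2u,Au}=K[hu]+O(1)$. The lemma follows with $\theta=1-\lambda^2M_0/\Mc$.
\end{proof}

\subsection*{Step 3 (Boundedness away from $S$)}
Call $\chi\in C_b^\infty$ \emph{admissible} if it vanishes near $S$. For $\sigma\geq1/2$, consider the statement
\begin{equation}\tag{$B_\sigma$}
\sup_{0\leq t<T}\|\chi u(t)\|_{H^\sigma}<\infty\quad\text{for every admissible }\chi.
\end{equation}
We prove $(B_{1/2})$. Let $f\in C_b^\infty$ satisfy $0\leq f\leq1$ and $\mu(\supp f)<\Mc$. Choose $M_0$ strictly between these two masses. Since $\supp f$ is closed, \eqref{eq:LL} gives
\begin{equation}\label{eq:small}
\int_{\supp f}|u(t)|^2\leq M_0\qquad\text{for $t$ close to }T.
\end{equation}
Take $C_1$ from Lemma~\ref{lem:flux}, and take $\theta,C_2$ from Lemma~\ref{lem:coer} with $\kappa=\frac32\|\nabla f\|_{L^\infty}+1$. Set $c=C_1/(3\theta)$. Then choose $t_0$ so that $c(T-t_0)\leq1/2$ and \eqref{eq:small} holds on $[t_0,T)$.

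By Lemma~\ref{lem:coer}, the integrand in \eqref{eq:flux} is at most $3cC_2+C_1$. Hence $\cE_{h^3}[u]$ is bounded above on $[t_0,T)$. Applying Lemma~\ref{lem:coer} again, to $h^{3/2}$, we find that $h^{3/2}u$ is bounded in $H^{1/2}$. On $\{f=1\}$ we have $h\geq1/2$. So $\chi u$ is bounded in $H^{1/2}$ for every $\chi\in C_b^\infty$ supported in $\{f=1\}$.

Each point outside $S$ is the center of a closed ball of $\mu$-measure less than $\Mc$. The closed exterior of a large ball also has measure less than $\Mc$. A finite partition of unity therefore gives $(B_{1/2})$. In particular $S\neq\emptyset$, since otherwise $\chi\equiv1$ would be admissible.

\subsection*{Step 4 (Higher Regularity and Strong Convergence)}
Assume $u_0\in H^s$ with $s\geq1/2$. Let $f$ and $\tilde f$ be admissible with values in $[0,1]$, and let $\tilde f=1$ within a positive distance of $\supp f$. Put $\tilde u=\tilde fu$. Let $\chi(t,\cdot)$ be supported in $\supp f$, with $\chi$ and $\pt_t\chi$ bounded in $C_b^\infty$. Then $v=\chi u=\chi\tilde u$ solves
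\begin{equation}\label{eq:v}
\pt_tv=-iAv+iVv+(\pt_t\chi+\cC_\chi)\tilde u+F,\qquad F=-i\chi A(1-\tilde f)u.
\end{equation}
Away from the origin, the kernel of $A$ is smooth, with derivatives that are integrable at infinity. So $F$ is bounded in every Sobolev space.

We claim that $(B_\sigma)$ implies
\begin{equation}\label{eq:Vmult}
\|Vv\|_{H^\tau}\lesssim\|v\|_{H^\tau}\qquad\text{for }0\leq\tau\leq\sigma+\tfrac12,
\end{equation}
uniformly in $t$. Near $\supp f$, the function $V-V_{\tilde u}$ is bounded with all its derivatives, so it suffices to treat $V_{\tilde u}$. By \eqref{eq:V}, $\|V_{\tilde u}\|_{L^\infty}\lesssim1$. The Hardy--Littlewood--Sobolev inequality and the Leibniz rule \eqref{eq:KP} give
$$\||\nabla|^{\sigma+1/2}V_{\tilde u}\|_{L^3}\lesssim\||\nabla|^\sigma|\tilde u|^2\|_{L^{6/5}}\lesssim\|\tilde u\|_{H^\sigma}\|\tilde u\|_{L^3}\lesssim1.$$
By \eqref{eq:KP} and $H^{\sigma+1/2}\subset L^6$, multiplication by $V_{\tilde u}$ is bounded on $H^{\sigma+1/2}$. Interpolation with $L^2$ proves \eqref{eq:Vmult}.

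Next we show that $(B_\sigma)$ with $\sigma<s$ implies $(B_\tau)$ for $\tau=\min(s,\sigma+\frac12)$. Let $\vartheta$ be smooth and nondecreasing, with $\vartheta=0$ on $(-\infty,0]$ and $\vartheta=1$ on $[\frac12,\infty)$. For $t_0\leq t<T$ take
$$\chi(t,x)=\vartheta\big(f(x)-c(t-t_0)\big),\qquad c=\|\nabla f\|_{L^\infty},\qquad c(T-t_0)\leq\tfrac12.$$
Then $\chi=1$ on $\{f=1\}$ and $\pt_t\chi+|\nabla\chi|\leq0$. By \eqref{eq:v}, $e^{itA}v$ is $C^1$ with values in $H^\tau$, and
$$\frac12\frac d{dt}\|v\|_{H^\tau}^2\leq C\|v\|_{H^\tau}^2+C+\Re\ps{\tilde u,\chi\ps{\nabla}^{2\tau}(\pt_t\chi+\cC_\chi)\tilde u}.$$
The difference $A-\ps\nabla$ has order $-1$. Hence, up to an operator bounded from $H^{\tau-1/2}$ to $H^{1/2-\tau}$, the operator in the last term has the symbol
$$\ps\xi^{2\tau}\chi\Big(\pt_t\chi+\frac{\xi}{\ps\xi}\cdot\nabla\chi\Big)\leq0.$$
By the sharp G\aa rding inequality \eqref{eq:Gar}, that term is at most $C\|\tilde u\|_{H^{\tau-1/2}}^2\lesssim1$. Gronwall's lemma now bounds $v$ in $H^\tau$. Since $f$ was arbitrary, $(B_\tau)$ holds. After finitely many steps we reach $(B_s)$.

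Finally, take a time-independent admissible $\chi$ in \eqref{eq:v}. By $(B_s)$, \eqref{eq:Vmult} and the boundedness of $\cC_\chi$ on $H^s$, the derivative $\pt_t(e^{itA}v)$ is bounded in $H^s$. So $\chi u(t)$ converges in $H^s$, and the limit is $\chi u_*$ by \eqref{eq:LL}. This proves $(ii)$.

\subsection*{Step 5 (Conclusion)}
By $(ii)$, we have $\mu=|u_*|^2$ on $\R^3\setminus S$, which is $(i)$. For $(iii)$, suppose $\chi(x_j)\neq0$. Apply \eqref{eq:mass} and \eqref{eq:Cal} to the function $(1-|x-x_j|/R)_+$ on the interval $[t,T)$, with $R=2C_0M(T-t)/\Mc$. This gives
$$\int_{B(x_j,R)}|u(t)|^2\geq M_j-\frac{C_0M(T-t)}R\geq\frac{\Mc}2.$$
On the other hand, $\int_{B(x_j,R)}|\chi u|^2\leq\frac\pi2RK[\chi u]$ by \eqref{eq:Kato}. Letting $t\to T^-$ proves $(iii)$. \hfill$\blacksquare$

\section{Proofs of Theorems \ref{thm:open} and \ref{thm:multi}}

\subsection*{Step 1 (A Weighted Kinetic Energy)}
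For $z>0$ put $U(\cdot,z)=e^{-zA}u$ and $D_z=(\nabla,m)e^{-zA}$. By Plancherel's theorem,
\begin{equation}\label{eq:ext}
\ps{u,Au}=2\int_0^\infty\|D_zu\|_{L^2}^2\,dz=2\int_0^\infty\!\!\int\big(|\nabla U|^2+m^2|U|^2\big)\,dx\,dz.
\end{equation}
Given points $X_1,\dots,X_L$ and $R>0$, define
\begin{equation}\label{eq:w}
r(x)=\min_j|x-X_j|,\qquad w=\min(r/R,1),\qquad\omega=\sqrt w,
\end{equation}
and
$$\Gamma=\int_0^\infty\!\!\int w\big(|\nabla U|^2+m^2|U|^2\big)\,dx\,dz.$$

\begin{lemma}\label{lem:gain}
We have $K[\omega u]\leq4\Gamma+C_LM[u]/R$, where $C_L$ depends only on $L$.
\end{lemma}

\begin{proof}
By subordination, $e^{-zA}$ is the convolution with
$$\frac{z}{16\pi^2}\int_0^\infty s^{-3}e^{-sm^2}e^{-(z^2+|x|^2)/4s}\,ds.$$
Since $me^{-sm^2}\leq s^{-1/2}$, the kernel of $D_z$ is bounded by $C(z+|x|)^{-4}$, uniformly in $m$. The norm of this bound in $L^2(dz)$ is $C|x|^{-7/2}$. Moreover,
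$$|\omega(x)-\omega(y)|\leq R^{-1/2}\sum_j\frac{|x-y|}{|x-X_j|^{1/2}+|y-X_j|^{1/2}}.$$
Minkowski's inequality thus gives
$$\big\|([D_z,\omega]u)(x)\big\|_{L^2(dz)}\leq CR^{-1/2}\sum_j\int\mathcal K(x-X_j,y-X_j)|u(y)|\,dy,$$
where $\mathcal K(x,y)=|x-y|^{-5/2}(|x|^{1/2}+|y|^{1/2})^{-1}$. This kernel is symmetric and satisfies $\int\mathcal K(x,y)|y|^{-3/2}dy=C|x|^{-3/2}$ with $C<\infty$. By Schur's test it is bounded on $L^2$. Now apply \eqref{eq:ext} to $\omega u$, write $D_z\omega u=\omega D_zu+[D_z,\omega]u$, and use $|\nabla|\leq A$.
\end{proof}

\subsection*{Step 2 (Virial Estimate with Moving Centers)}
Let $\beta(\xi)=(1-|\xi|)_+^4\,\xi$ for $\xi\in\R^3$. A direct calculation shows that $\nabla\beta$ is symmetric and Lipschitz, and that
\begin{equation}\label{eq:beta}
\min(|\xi|,1)\,I\leq I-\nabla\beta(\xi)\leq C\min(|\xi|,1)\,I,\qquad|\Delta\dv\beta(\xi)|\leq\frac C{|\xi|}.
\end{equation}

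\begin{prop}\label{prop:virial}
For each $L\geq1$ there is $\delta_L\in(0,1]$ with the following property. Let $0<\delta\leq\delta_L$ and $N\geq1$. Let $u\in C^0([0,T];H^{1/2})$ be a nonzero solution of \eqref{eq:pde}. Let $X_1,\dots,X_L$ be Lipschitz curves with $|\dot X_j|\leq\delta$ such that, with $r$ as in \eqref{eq:w},
\begin{equation}\label{eq:conc}
\int_{\{r>N/K[u(t)]\}}|u(t)|^2\leq\delta\qquad\text{for }0\leq t\leq T.
\end{equation}
If $L\geq2$, assume also that there are $d\geq T$ and points $a_j$ with $|a_i-a_j|\geq10d$ for $i\neq j$ and $|X_j(t)-a_j|\leq d$. Then
\begin{equation}\label{eq:virial}
-\delta T^2E[u_0]\leq C_*T+\int b_0\cdot J[u_0].
\end{equation}
Here $C_*$ depends only on $L,N,M$, and $b_0$ is a real vector field in $W^{1,\infty}$. For $L=1$,
$$b_0(x)=(\delta T)^2\beta\Big(\frac{x-X_1(0)}{\delta T}\Big)+Y\qquad\text{with a constant vector }|Y|\leq\tfrac12(\delta T)^2.$$
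\end{prop}

\begin{proof}
In this proof, $C$ depends only on $L$. For $L=1$ put $\chi_1\equiv1$. For $L\geq2$ put $\chi_j=\chi((x-a_j)/d)$, where $\chi\in C_c^\infty(B(0,3))$ equals $1$ on $B(0,2)$. Define
$$R(t)=\delta(T-t),\qquad\xi_j=\frac{x-X_j(t)}{R(t)},\qquad Y_j(t)=-\int_t^TR\,\dot X_j\,ds,$$
and
$$b(t,x)=\sum_{j=1}^L\Big(R^2\beta(\xi_j)+Y_j\chi_j(x)\Big),\qquad b_0=b(0,\cdot).$$
Note that $|Y_j|\leq R^2/2$. The balls $B(X_j,R)$ are disjoint, and $\chi_j=1$ on the $j$-th one. If $L\geq2$, then $R\leq\delta d$, and on $\supp\nabla\chi_j$ we have $w=1$ and $r\leq4d$. So, for small $\delta_L$, \eqref{eq:beta} gives
\begin{equation}\label{eq:b1}
\nabla b=R(I-\Sigma),\qquad|\Sigma|\leq Cw,\qquad\Sigma+\Sigma^{\mathsf T}\geq wI,\qquad|\Delta\dv b|\leq\frac Cr.
\end{equation}
Furthermore,
$$\pt_tb=R\sum_j\Big(-\delta\big(2\beta(\xi_j)-\nabla\beta(\xi_j)\xi_j\big)+\big(\chi_jI-\nabla\beta(\xi_j)\big)\dot X_j\Big).$$
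Checking separately inside and outside the balls, we find
\begin{equation}\label{eq:b2}
|\pt_tb|\leq C\delta Rw,\qquad|\nabla\pt_tb|\leq C\delta R\,\frac wr.
\end{equation}

\emph{The identity.} We claim that, in integrated form,
\begin{align}\label{eq:vid}
\frac d{dt}\int b\cdot J[u]={}&\int\pt_tb\cdot J[u]+\int_0^\infty\!\!\int\Big(2\Re\sum_{k,l}\pt_kb_l\,\overline{\pt_kU}\,\pt_lU-\frac12(\Delta\dv b)|U|^2\Big)dx\,dz\nonumber\\
&-\frac12\iint\frac{(b(x)-b(y))\cdot(x-y)}{|x-y|^3}\rho(x)\rho(y)\,dx\,dy.
\end{align}
The term with $\Delta\dv b$ is at most $CM$ in absolute value. Indeed, by \eqref{eq:Kato},
$$\int_0^\infty\!\!\int\frac{|U|^2}{|x-X_j|}\,dx\,dz\leq\frac\pi2\int_0^\infty\ps{u,|\nabla|e^{-2zA}u}\,dz\leq\frac\pi4M.$$
All terms in \eqref{eq:vid} are continuous in $u\in H^{1/2}$, uniformly in time, so we may assume $u_0\in H^2$ in deriving it. The last term is $\int\rho\,b\cdot\nabla V$, the contribution of the potential. Let $\mathcal B=b\cdot\nabla+\frac12\dv b$, which is antisymmetric. The contribution of $A$ is
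$$2\Re\ps{Au,\mathcal Bu}=-\int_0^\infty\pt_z\,2\Re\ps{AU,\mathcal BU}\,dz=\int_0^\infty2\Re\ps{-\Delta U,\mathcal BU}\,dz.$$
Integration by parts in $x$ gives \eqref{eq:vid}.

\emph{The estimates.} By \eqref{eq:b1} and \eqref{eq:ext}, the second term in \eqref{eq:vid} is at most
$$R\ps{u,Au}-R\Gamma+CM.$$
On the segment from $x$ to $y$ we have $w\leq w(x)+|x-y|/R$. So the third term is at most
$$-\frac R2\cD[u]+CR\int wV\rho+CM^2.$$
For the first term, let $k=\pt_tb/w$. By \eqref{eq:b2}, $|k|+r|\nabla k|\leq C\delta R$. Hardy's inequality and \eqref{eq:mult} give
$$\Big|\int\pt_tb\cdot J[u]\Big|=\Big|\int k\cdot J[\omega u]\Big|\leq C\delta RK[\omega u].$$

It remains to bound $\int wV\rho=\iint w(x)\rho(x)\rho(y)|x-y|^{-1}$. Put $\ell=N/K[u]$. The pairs with $|x-y|\geq r(x)/2$ contribute at most $2M^2/R$. The pairs with $r(x)\leq2\ell$ contribute at most $2\ell\,\cD[u]/R$, which we bound by \eqref{eq:GN}. All other pairs have $r(y)>\ell$, and for them we use \eqref{eq:conc} and \eqref{eq:Kato}. Altogether,
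\begin{equation}\label{eq:pot}
\int wV\rho\leq\frac{2M^2}R+\frac{4NM}{\Mc R}+\frac\pi2\,\delta K[\omega u].
\end{equation}
We have shown that
$$\frac d{dt}\int b\cdot J[u]\leq2E[u_0]R-R\Gamma+C\delta RK[\omega u]+C(L,N,M).$$
By Lemma~\ref{lem:gain}, the right side is at most $2E[u_0]R+C_*$ if $4C\delta_L\leq1$. Since $b(t)\to0$ in $W^{1,\infty}$ as $t\to T$, integration over $[0,T]$ gives \eqref{eq:virial}.
\end{proof}

\subsection*{Step 3 (Following the Concentration Points)}
A solution that is almost real up to a phase carries almost no mass current. This provides slow curves $X_j$.

\begin{lemma}\label{lem:track}
Let $u$ solve \eqref{eq:pde} on $[0,T]$, and let $0<\eps\leq\Mc/4$. Suppose that for each $t$ there are $\gamma(t)\in\R$ and closed balls $B_j(t)$, $1\leq j\leq L$, with centers $y_j(t)$ and radius $\ell(t)$, such that:
\begin{enumerate}
\item[$(a)$] $\|u(t)-e^{i\gamma(t)}|u(t)|\|_{L^2}\leq\eps$;
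\item[$(b)$] $u(t)$ has mass at least $\Mc/2$ in each $B_j(t)$, and at most $\eps$ outside their union;
\item[$(c)$] $\dist(B_j(s),B_j(t))\leq\dist(B_j(s),B_i(t))$ for all $i,j,s,t$.
\end{enumerate}
Then there are Lipschitz curves $X_j$ with $|\dot X_j|\leq C\eps\sqrt M$ and $|X_j(t)-y_j(t)|\leq2\ell(t)$, where $C$ is universal.
\end{lemma}

\begin{proof}
The quadratic form of $\cC_f$ vanishes on real functions. So $(a)$, \eqref{eq:mass} and \eqref{eq:Cal} give
$$\Big|\frac d{dt}\int f\rho\Big|\leq2C_0\eps\sqrt M\,\|\nabla f\|_{L^\infty}.$$
Let $D=\dist(B_j(s),B_j(t))$ and $f=(D-\dist(x,B_j(s)))_+$. By $(b)$ and $(c)$, we have $\int f\rho(s)\geq D\Mc/2$ and $\int f\rho(t)\leq D\eps$. Hence $D\leq\kappa|t-s|$ with $\kappa=8C_0\eps\sqrt M/\Mc$, and so
$$|y_j(t)-y_j(s)|\leq\ell(t)+\ell(s)+\kappa|t-s|.$$
Define the coordinates of $X_j$ by
$$X_j^k(t)=\inf_{0\leq s\leq T}\big(y_j^k(s)+\ell(s)+\kappa|t-s|\big).$$
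They are $\kappa$-Lipschitz and satisfy $|X_j^k(t)-y_j^k(t)|\leq\ell(t)$.
\end{proof}

\subsection*{Step 4 (Proof of Theorem \ref{thm:open})}
Let $\delta=\min(\delta_1,1/\Lambda)$. Choose $\eps\leq\min(\delta,\Mc/4)$ so small that the speed in Lemma~\ref{lem:track} is at most $\delta$ when $M\leq2\Mc$. Let $\alpha\leq\Mc$ and $N$ be given by Lemma~\ref{lem:comp} in Appendix~\ref{app:B} for this $\eps$.

Suppose that $u_0$ satisfies \eqref{eq:hyp} and that the solution is global. Negative energy implies $\cD[u(t)]>2K[u(t)]$ and $M>\Mc$. So Lemma~\ref{lem:comp} applies at each time, and it gives the hypotheses of Lemma~\ref{lem:track} with $L=1$ and $\ell=N/K[u]$. For every $T>0$ we obtain a curve $X_1$ that satisfies \eqref{eq:conc} with $3N$ in place of $N$. The point $X_1(0)$ stays bounded as $T\to\infty$. Dividing \eqref{eq:virial} by $\delta T^2$ gives
$$|E[u_0]|\leq\frac{C_*}{\delta T}+\delta\int\beta\Big(\frac{x-X_1(0)}{\delta T}\Big)\cdot J[u_0]+\frac\delta2|P[u_0]|.$$
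The integral tends to zero as $T\to\infty$. This is clear for $u_0\in C_c^\infty$, and it follows in general because these quadratic forms are uniformly bounded on $H^{1/2}$ by \eqref{eq:multLip}. Hence $|E[u_0]|\leq\frac\delta2|P[u_0]|\leq\frac12|E[u_0]|$, a contradiction. \hfill$\blacksquare$

\begin{remark}
For radial data we may take $X_1\equiv0$ and $Y=0$. Newton's theorem gives $wV\leq M/R$, which replaces \eqref{eq:pot}, the only place where \eqref{eq:conc} was used. So every radial $u_0\in H^{1/2}$ with negative energy blows up in finite time, with no condition on its mass, smoothness or decay.
\end{remark}

\subsection*{Step 5 (Proof of Theorem \ref{thm:multi})}
For any mass larger than $\Mc$ there is a real radial $g\in C_c^\infty$ of that mass with $E[g]<0$. Indeed, the sharpness of \eqref{eq:GN}, rearrangement and density give such a function with $\cD[g]>2K[g]$. We then concentrate it by the $L^2$-scaling, using $A\leq|\nabla|+m$. This shows that the set \eqref{eq:hyp} is nonempty. With Theorems~\ref{thm:main} and~\ref{thm:open}, it also settles the case $L=1$.

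Let $L\geq2$. We choose the parameters in the following order. Put $\delta=\delta_L$. Choose $\eps$ so that $\eps'=(L+1)\eps\leq\min(\delta,\Mc/4)$, and so that Lemma~\ref{lem:track} with $\eps'$ gives speed at most $\delta$ when $M\leq(L+1)\Mc$. Take $\alpha,N$ from Lemma~\ref{lem:comp} for $\eps$. Choose $g$ as above with
$$\Mc<M[g]<\Mc+\min(\alpha,\eta/L,\Mc/L).$$
Choose $T$ with $\delta T|E[g]|>C_*$, where $C_*$ belongs to the parameters $L$, $6LN$ and $M=LM[g]$. Finally, let $a_1,\dots,a_L$ be equally spaced on a circle centered at the origin, with neighbors at distance $10d$, and put
$$u_0=\sum_{j=1}^Lg(\cdot-a_j).$$
Below, $d$ is large and $o(1)$ refers to $d\to\infty$, uniformly in time. We have $M[u_0]=M$ and $E[u_0]=LE[g]+o(1)\leq E[g]$. By uniqueness, $u(t)$ is invariant under the rotation that permutes the $a_j$ cyclically. By \eqref{eq:mass} and \eqref{eq:Cal}, as long as the solution exists and $t\leq T$,
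\begin{equation}\label{eq:out}
\int_{\R^3\setminus\bigcup_jB(a_j,d/2)}|u(t)|^2=O(T/d)=o(1).
\end{equation}

Suppose that $u$ exists on $[0,T]$. By \eqref{eq:GN}, $2|E[g]|\leq\frac12\cD[u]\leq(L+1)K[u]$, so $K[u]$ is bounded below independently of $d$. Take a partition $\sum_{j=0}^L\zeta_j^2=1$ with $|\nabla\zeta_j|\lesssim1/d$. For $j\geq1$ we require that $\zeta_j=\zeta(|x-a_j|/d)$ equal $1$ on $B(a_j,d)$ and vanish outside $B(a_j,2d)$. Put $v=\zeta_1u$. By \eqref{eq:IMS}, \eqref{eq:V}, \eqref{eq:out} and the symmetry,
\begin{align*}
LK[v]&\leq K[u]+O(1/d)=(1+o(1))K[u],\\
L\cD[v]&\geq\cD[u]-2\|V\|_{L^\infty}M[\zeta_0u]-O(1/d)\geq(2-o(1))K[u].
\end{align*}
Thus $\cD[v]\geq(2-o(1))K[v]$. Also $M[g]-o(1)\leq M[v]\leq M[g]$. Since $\cD[v]\leq3K[v]$ by \eqref{eq:GN}, we get $K[v]\geq K[u]/(2L)$.

Lemma~\ref{lem:comp} therefore applies to $v$. It gives a phase and a ball $B_1(t)$ of radius
$$\ell=N/K[v]\leq2LN/K[u]=O(1).$$
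By \eqref{eq:out}, this ball meets $B(a_1,d/2)$. Let the $B_j(t)$ be its images under the rotations. By symmetry and \eqref{eq:out}, the hypotheses of Lemma~\ref{lem:track} hold with $\eps'$. The resulting curves satisfy $|X_j-a_j|\leq d$, and they satisfy \eqref{eq:conc} with $6LN$ in place of $N$. Since $u_0$ is real, $J[u_0]=0$. So \eqref{eq:virial} gives $\delta T|E[g]|\leq C_*$, contrary to the choice of $T$.

Hence $u$ blows up no later than time $T$. Its singular set $S$ is nonempty and invariant under the rotation. By \eqref{eq:out}, it lies in the union of the disjoint balls $B(a_j,d)$. So $S$ has at least $L$ points. It has at most $L$ points because $M<(L+1)\Mc$. \hfill$\blacksquare$

\appendix
\section{Standard Estimates}\label{app:A}

\subsection{Coulomb potentials and multipliers}
The inequalities of Kato and Hardy state that, for every $a\in\R^3$,
\begin{equation}\label{eq:Kato}
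\int\frac{|v|^2}{|x-a|}\leq\frac\pi2K[v],\qquad\Big\|\frac v{|x-a|}\Big\|_{L^2}\leq2\|\nabla v\|_{L^2}.
\end{equation}
They imply
\begin{equation}\label{eq:V}
\|V_v\|_{L^\infty}\leq\frac\pi2K[v],\quad\int V_u|v|^2\leq\frac\pi2M[u]K[v],\quad\|V_uv\|_{L^2}\leq2M[u]\|\nabla v\|_{L^2}.
\end{equation}
Suppose that $|k|\leq B$ and $\|(\nabla k)v\|_{L^2}\leq B\|\nabla v\|_{L^2}$ for all $v\in H^1$. Interpolation between $L^2$ and $\dot H^1$ gives
\begin{equation}\label{eq:mult}
K[kv]\lesssim B^2K[v],\qquad\Big|\int k\cdot J[v]\Big|\lesssim BK[v],
\end{equation}
the latter for real vector fields $k$. Interpolation between $L^2$ and $H^1$ gives likewise
\begin{equation}\label{eq:multLip}
\|kv\|_{H^{1/2}}\lesssim\|k\|_{W^{1,\infty}}\|v\|_{H^{1/2}},\qquad\Big|\int k\cdot J[v]\Big|\lesssim\|k\|_{W^{1,\infty}}\|v\|_{H^{1/2}}^2.
\end{equation}
We also use the fractional Leibniz rule \cite{GrOh}. For $\sigma>0$, $1<p<\infty$ and $1<p_i,q_i\leq\infty$ with $1/p=1/p_i+1/q_i$,
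\begin{equation}\label{eq:KP}
\||\nabla|^\sigma(fg)\|_{L^p}\lesssim\||\nabla|^\sigma f\|_{L^{p_1}}\|g\|_{L^{q_1}}+\|f\|_{L^{p_2}}\||\nabla|^\sigma g\|_{L^{q_2}}.
\end{equation}

\subsection{Localization and commutators}
We have $0\leq A-|\nabla|\leq m$. Off the diagonal, the kernel of $A$ is bounded by $\pi^{-2}|x-y|^{-4}$, and
\begin{equation}\label{eq:Gag}
K[v]=\frac1{2\pi^2}\iint\frac{|v(x)-v(y)|^2}{|x-y|^4}\,dx\,dy;
\end{equation}
see \cite[Sections 7.11 and 7.12]{LiLo}. Expanding the integrand gives the localization formula of Lieb and Yau \cite{LiYa88}: for a bounded real Lipschitz function $\chi$,
\begin{equation}\label{eq:IMS}
K[\chi v]=\Re\ps{\chi^2v,|\nabla|v}+\frac1{2\pi^2}\iint\frac{(\chi(x)-\chi(y))^2}{|x-y|^4}\Re\big(\overline{v(x)}v(y)\big)\,dx\,dy.
\end{equation}
By Young's inequality, the last term is $O(\|\chi\|_{L^\infty}\|\nabla\chi\|_{L^\infty}M[v])$, even with absolute values inside the integral.

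Calder\'on's commutator estimate (\cite{Ca}; see also \cite{St} and \cite[Appendix~B]{LeLe}) reads
\begin{equation}\label{eq:Cal}
\|\cC_f\|_{L^2\to L^2}\leq C_0\|\nabla f\|_{L^\infty}.
\end{equation}
By scaling, $C_0$ can be taken independent of $m$. Since $[\pt_k,\cC_f]=\cC_{\pt_kf}$, the operator $\cC_f$ is bounded on every $H^s$, $s\geq0$, when $f\in C_b^\infty$. Solutions of \eqref{eq:pde} satisfy \cite[Lemma~1]{LeLe}
\begin{equation}\label{eq:mass}
\frac d{dt}\int f|u|^2=\ps{u,\cC_fu}\qquad\text{for }f\in W^{1,\infty}.
\end{equation}
Finally, the sharp G\aa rding inequality \cite[Theorem 18.1.14]{Ho} states that a symbol $p\in S^{2\tau}_{1,0}$ with $p\leq0$ satisfies
\begin{equation}\label{eq:Gar}
\Re\ps{v,p(x,-i\nabla)v}\leq C\|v\|_{H^{\tau-1/2}}^2,
\end{equation}
where $C$ is uniform on bounded sets of symbols.

\section{Functions of Nearly Critical Mass}\label{app:B}

The following is a standard consequence of concentration-compactness.

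\begin{lemma}\label{lem:comp}
For every $\eps>0$ there are $\alpha>0$ and $N\geq1$ with the following property. If $v\in H^{1/2}\setminus\{0\}$ satisfies $M[v]\leq\Mc+\alpha$ and $\cD[v]\geq(2-\alpha)K[v]$, then there are $\gamma\in\R$ and $y\in\R^3$ with
$$\big\|v-e^{i\gamma}|v|\big\|_{L^2}\leq\eps,\qquad\int_{|x-y|>N/K[v]}|v|^2\leq\eps.$$
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $v_n$ for $\alpha=1/n$ and $N=n$. By scaling we may assume $K[v_n]=1$. Then \eqref{eq:GN} gives $M[v_n]\to\Mc$ and $\cD[v_n]\to2$. Since $\cD[v_n]\lesssim\|v_n\|_{L^{12/5}}^4$, the sequence does not tend to zero in $L^{12/5}$. By Lions' vanishing lemma in $H^{1/2}$ \cite[Appendix~B]{LeLe}, after translations and extraction, $v_n\wto v\neq0$ in $H^{1/2}$.

By local compactness, $\bar v(v_n-v)\to0$ strongly and $|v_n-v|^2\wto0$ weakly in $L^{6/5}$. Hence $\cD[v_n]=\cD[v]+\cD[v_n-v]+o(1)$. Put $p=M[v]/\Mc$ and $q=K[v]$, both in $(0,1]$. Applying \eqref{eq:GN} to $v$ and to $v_n-v$ gives
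$$1\leq pq+(1-p)(1-q).$$
This forces $p=q=1$. So $v_n\to v$ in $H^{1/2}$, and $v$ is an optimizer of \eqref{eq:GN}. Applying \eqref{eq:GN} to $|v|$ gives $K[|v|]\geq K[v]$. By \eqref{eq:Gag}, $v$ then has constant phase. Thus $v_n$ satisfies the conclusion for large $n$, a contradiction.
\end{proof}

\end{document}
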